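\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\d{{\rm d}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\W{\mathbb{W}}
\def\Z{\mathbb{Z}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\eps{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title{Large deviations and exact tail asymptotics for the stationary solution of the randomly forced Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the far tails of stationary Burgers turbulence on the torus, for a homogeneous Gaussian force that is white in time and smooth in space. First, we prove a large deviation principle for the rescaled stationary solution, whose rate function is governed by the inviscid equation. Second, by resolving the viscous shock layers, we prove the law $\log\P(|\nabla^k u|>a)\asymp-(\nu^k a)^{3/(k+1)}$ predicted by Balkovsky, Falkovich, Kolokolov and Lebedev in 1997, for every $k\ge0$ and in every dimension. In dimension one we identify the exact constant for every derivative and for both signs. Furthermore, for a class of forces that includes the single-mode force, we compute in closed form the constants for all derivatives of order $k\ge1$ and for the velocity increments.
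\end{abstract}

\section{Introduction}

In a turbulent flow, very large velocity gradients occur much more often than Gaussian statistics would allow. The standard model for this intermittency is the randomly forced Burgers equation; see the survey \cite{BecKhanin}. We study it on the torus $\T^d=\R^d/(2\pi\Z)^d$:
\begin{equation}\label{eq:burgers}
 \d u+(u\cdot\nabla)u\,\d t=\nu\Delta u\,\d t+\nabla\,\d W(t,x),\qquad u=\nabla h,
\end{equation}
where $\nu>0$ and $W$ is a two-sided Wiener process, smooth and homogeneous in $x$. We will prove a large deviation principle (LDP) for large excursions of the stationary solution of \eqref{eq:burgers}, and deduce from it the tails of the velocity, its derivatives and its increments. For example, let $d=1$ and let the force have covariance $Q(x-y)\delta(t-s)$, with $Q''$ nondecreasing on $[0,\pi]$. Then, as $a\to\infty$,
\begin{equation}\label{eq:example}
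 \log\P(\partial_xu>a)\sim-\frac{2a^3}{3|Q''(0)|},\qquad
 \log\P(\partial_xu<-a)\sim-\frac{4\,(2\nu a)^{3/2}}{9\pi Q(0)} .
\end{equation}

These tails have been studied in physics since the 1990s. The cubic right tail was derived by Polyakov \cite{Polyakov}, by Gurarie and Migdal \cite{GM} and by Gotoh and Kraichnan \cite{GK}. Balkovsky, Falkovich, Kolokolov and Lebedev \cite{BFKL} applied a saddle-point (instanton) approximation to a path integral and predicted, for $d=1$, that
\begin{equation}\label{eq:BFKL}
 \log\P(|\partial_x^ku|>a)\sim-C_k\,(\nu^ka)^{3/(k+1)},\qquad k=0,1,2,\dots,
\end{equation}
with undetermined constants $C_k$ depending on the large-scale form of the force. The exponent $3/2$ for $k=1$ was called into question when the simulations of Gotoh \cite{Gotoh} gave a local exponent near $1.15$. It was later supported by numerical computations of the instanton \cite{CS,GGSV}. This viscous tail lies beyond the range of the $-7/2$ power law discussed in \cite{EKMS97,EV}, which we do not consider. Tails for the unforced equation with white noise initial data were studied in \cite{ARE}.

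On the mathematical side, the stationary solution was constructed by Sinai \cite{Sinai}, and by E, Khanin, Mazel and Sinai \cite{EKMS} in the inviscid case; see \cite{DS,GIKP} for higher dimensions. Boritchev \cite{Bor13,Bor16} and Boritchev and Kuksin \cite{BK} obtained moment bounds with sharp powers of $\nu$ for each fixed order of the moment. For the equation with rough noise on an interval, exponential and Gaussian upper bounds for norms of the stationary solution were recently proved in \cite{BFZ26,DJP}. To our knowledge, neither the exponents in \eqref{eq:BFKL} nor the existence of the constants $C_k$ has been proved before.

Our starting point is an idea of Liu and Tang \cite{LT}, who developed it for equations with infinite delay following Gao, Liu, Sun and Zheng \cite{GLSZ}; see also \cite{LTZ}. They write the pull-back stationary solution as a measurable function of the whole two-sided Wiener path. They then show that the remote past is still forgotten when a control of finite energy is added. The weak convergence method \cite{BD} gives an LDP for the stationary solution, and the LDP for the invariant measure follows by contraction, with no analysis of a quasi-potential.

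There is no small parameter in \eqref{eq:burgers}. However, $\lambda^{-1}u(t/\lambda)$ solves the same equation with noise amplitude $\lambda^{-3/2}$ and viscosity $\nu/\lambda$, so the idea can be applied to tails. Two obstacles arise. The first is that the viscosity vanishes with the noise. Hence the dissipativity used in \cite{GLSZ,LT,LTZ} is lost, and the stationary LDPs at fixed viscosity \cite{BFZ24,BFZ26} do not apply; the inviscid LDP of \cite{DWZZ} concerns finite time intervals. We use instead the damping produced by the nonlinearity during long periods of weak forcing, a mechanism familiar from \cite{BK,DS,EKMS}. The second obstacle is that large derivatives occur in layers of vanishing width, which the contraction principle does not see.

The proof has four steps. Firstly, we show that the map from the viscosity and the noise path to the stationary solution is continuous at zero viscosity and at every path of finite energy (Lemma \ref{lem:conv}). This is a pathwise form of the convergence condition in \cite{LT}, and it allows us to use Schilder's theorem in place of the variational formula. Secondly, we bound all derivatives in a shock layer by those of the $\tanh$ profile, through a sharp inequality for cumulants (Lemmas \ref{lem:layer} and \ref{lem:cumulant}). Thirdly, we show that the bound is nearly attained on a set of times of positive measure (Lemma \ref{lem:shock}); by stationarity this gives the matching lower bound on probabilities. Finally, we compute the constants by maximum principles and explicit optimal controls.

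Section \ref{sec:prelim} contains the notation and the results. Section \ref{sec:stationary} constructs the stationary solution, Section \ref{sec:LDP} proves the LDP, and Section \ref{sec:tails} proves the tail asymptotics. Appendix \ref{sec:tools} collects the analytic tools.

\section{Preliminary and main results}\label{sec:prelim}

Let $\Lambda\subset\Z^d\setminus\{0\}$ be a nonempty set, possibly finite, with $\Lambda\cap(-\Lambda)=\emptyset$. Let $q_j>0$, $j\in\Lambda$, satisfy $\sum_jq_j|j|^m<\infty$ for all $m$. The noise is
\begin{equation*}
 W(t,x)=\sum_{j\in\Lambda}\sqrt{q_j}\,\big(\beta_j(t)\cos(j\cdot x)+\tilde\beta_j(t)\sin(j\cdot x)\big),
\end{equation*}
where $\beta_j,\tilde\beta_j$ are independent two-sided Brownian motions. Its paths lie in the separable Fr\'echet space $\W=\{\omega\in C(\R;C^\infty(\T^d)):\omega(0)=0\}$, with the topology of uniform convergence of all $x$-derivatives on compact time intervals.

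Let $\cH$ be the Hilbert space with orthonormal basis $\{\sqrt{q_j}\cos(j\cdot x),\sqrt{q_j}\sin(j\cdot x)\}_{j\in\Lambda}$. It embeds continuously in every $C^m(\T^d)$. The energy of $\omega\in\W$ is
\begin{equation*}
 J(\omega)=\frac12\int_\R\|\dot\omega(s)\|_\cH^2\,\d s,\qquad\text{and we put}\qquad J_t(\omega)=\frac12\int_{-\infty}^t\|\dot\omega(s)\|_\cH^2\,\d s .
\end{equation*}
Here $J(\omega)=\infty$ unless $\omega$ is locally absolutely continuous with values in $\cH$. Set
\begin{equation*}
 B=\max_{|e|=1}\sum_jq_j(j\cdot e)^4 .
\end{equation*}
For $d=1$ we also set
\begin{equation*}
 Q(x)=\sum_jq_jj^2\cos(jx),\qquad D(\ell)=2\big(Q(0)-Q(\ell)\big),\qquad A(\ell)=\int_0^\ell D(s)\,\d s .
\end{equation*}
Thus $Q$ is the spatial covariance of the force, $B=|Q''(0)|$ and $A(2\pi)=4\pi Q(0)$. For $f\in\cH$ and $|e|=1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
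 |\partial_e^2f(x)|\le\sqrt B\,\|f\|_\cH,\qquad |f'(x+\ell)-f'(x)|\le\sqrt{D(\ell)}\,\|f\|_\cH\quad(d=1).
\end{equation}

For $\varphi\in C(\T^d)$ let $\osc\varphi=\max\varphi-\min\varphi$. Let $S(\varphi)\in[0,\infty]$ be the least $K$ such that $\varphi-K|x|^2/2$ is concave on $\R^d$. If $S(\varphi)<\infty$, we write $\partial^+\varphi(x)$ for the superdifferential and put
\begin{equation*}
 R(\varphi)=\max_{x}\rad\partial^+\varphi(x),
\end{equation*}
where $\rad$ is the radius of the smallest enclosing ball. For $d=1$, $R(\varphi)$ is half the largest jump of $\varphi'$. Proposition \ref{prop:sc} lists the properties of these quantities.

We work with the equation for the potential, for $\eps\ge0$ and $\omega\in\W$:
\begin{equation}\label{eq:HJ}
 \partial_t(h-\omega)+\tfrac12|\nabla h|^2=\eps\Delta h .
\end{equation}
For $\eps>0$, a solution is a continuous $C^\infty(\T^d)$-valued function satisfying \eqref{eq:HJ} classically. For $\eps=0$, we require $w=h-\omega$ to be a locally Lipschitz viscosity solution of $\partial_tw+\frac12|\nabla w+\nabla\omega|^2=0$. Define
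\begin{gather*}
 \rho(\omega;s,t)=\sup_{s\le r\le t}\|\omega(r)-\omega(t)\|_{C^4},\\
 \W_*=\Big\{\omega\in\W:\ \liminf_{t\to-\infty}\rho(\omega;t-T,t)=0\ \text{ for all }T>0\Big\}.
\end{gather*}
The next proposition is a deterministic form of the known ``one force, one solution'' principle \cite{DS,GIKP,Sinai}.

\begin{proposition}\label{prop:stationary}
The Borel set $\W_*$ contains $\{J<\infty\}$, and $\P(W\in\W_*)=1$. For $\eps>0$ and $\omega\in\W_*$, Eq.~\eqref{eq:HJ} has exactly one solution $\cG^\eps(\omega)$ on $\R\times\T^d$ that vanishes at $(0,0)$. The map $\cG^\eps$ is Borel measurable.
\end{proposition}

The \emph{stationary solution} of \eqref{eq:burgers} is $u^\nu=\nabla\cG^\nu(W)$. By uniqueness, its law is invariant under translations in $t$ and $x$. The law of $u^\nu(0)$ is the unique invariant measure of \eqref{eq:burgers} on gradient fields \cite{GIKP,Sinai}.

For $\lambda>0$ and a function $g$ of time, write $g_\lambda(t)=\lambda^{-1}g(t/\lambda)$. Uniqueness and Brownian scaling give
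\begin{equation}\label{eq:scaling}
 \big(\cG^\nu(W)\big)_\lambda=\cG^{\nu/\lambda}(W_\lambda),\qquad W_\lambda\overset{\rm law}{=}\lambda^{-3/2}W .
\end{equation}
The rate function therefore involves the inviscid \emph{skeleton equation}
\begin{equation}\label{eq:skeleton}
 \partial_t(h-\omega)+\tfrac12|\nabla h|^2=0\ \text{ on }\R\times\T^d,\qquad \lim_{t\to-\infty}\osc h(t)=0,\qquad h(0,0)=0 .
\end{equation}
By Lemma \ref{lem:conv}, it has a unique solution $\cG^0(\omega)$ whenever $J(\omega)<\infty$. Fix $p\in[1,\infty)$ and give $\mathcal E=C(\R;L^p(\T^d;\R^d))$ the compact-open topology. For $\Phi\in\mathcal E$ put
\begin{equation*}
 \cI(\Phi)=\inf\{J(\omega):\ J(\omega)<\infty,\ \nabla\cG^0(\omega)=\Phi\},\qquad\inf\emptyset=\infty .
\end{equation*}

\begin{theorem}\label{thm:LDP}
Let $\lambda\to\infty$, and let $\nu=\nu(\lambda)>0$ satisfy $\nu/\lambda\to0$. Then $u^\nu_\lambda$ satisfies the LDP in $\mathcal E$ with speed $\lambda^3$ and good rate function $\cI$. Consequently, $\lambda^{-1}u^\nu(0)$ satisfies the LDP in $L^p$ with speed $\lambda^3$ and good rate function $\phi\mapsto\inf\{\cI(\Phi):\Phi(0)=\phi\}$.
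\end{theorem}

The tails are described by two constants that do not depend on $\nu$:
\begin{equation}\label{eq:kappa}
 \kappa_0=\inf_\omega\frac{J(\omega)}{\|\nabla\cG^0(\omega)(0)\|_\infty^3},\qquad
 \kappa=\inf_\omega\frac{J(\omega)}{R(\cG^0(\omega)(0))^3}.
\end{equation}
The infima run over the paths of finite energy for which the denominator is positive. In the next three theorems, $\nu>0$ is fixed and $u=u^\nu(0,\cdot)$.

\begin{theorem}\label{thm:tails}
In every dimension, $0<\kappa_0\le\kappa<\infty$ and
\begin{align}
 \lim_{a\to\infty}a^{-3}\log\P\big(|u(0)|>a\big)&=-\kappa_0,\label{eq:t1}\\
 \lim_{a\to\infty}a^{-3}\log\P\Big(\max_{|e|=1}e\cdot\partial_eu(0)>a\Big)&=-\frac2{3B},\label{eq:t2}\\
 \lim_{a\to\infty}(2\nu a)^{-3/2}\log\P\big(\operatorname{div}u(0)<-a\big)&=-\kappa.\label{eq:t3}
\end{align}
For each $k\ge1$ there are constants $0<c\le C<\infty$, independent of $\nu$, such that for all large $a$,
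\begin{equation}\label{eq:t4}
 -C(\nu^ka)^{3/(k+1)}\le\log\P\big(|\nabla^ku(0)|>a\big)\le-c\,(\nu^ka)^{3/(k+1)} .
\end{equation}
\end{theorem}

For $k\ge1$ let $m_k^\pm=\sup_y\big(\mp\tanh^{(k)}(y)\big)$. These numbers are positive, except that $m_1^+=0$. For instance, $m_1^-=1$, $m_2^\pm=4/(3\sqrt3)$, $m_3^+=2$ and $m_3^-=2/3$.

\begin{theorem}\label{thm:derivatives}
Let $d=1$.
\begin{enumerate}[i)]
\item For every $k\ge1$ and either sign, apart from the case $(k,\pm)=(1,+)$ covered by \eqref{eq:t2},
\begin{equation}\label{eq:t5}
 \lim_{a\to\infty}\Big(\frac{(2\nu)^ka}{m_k^\pm}\Big)^{-3/(k+1)}\log\P\big(\pm\partial_x^ku(0)>a\big)=-\kappa .
\end{equation}
\item Put $\lambda=(2\nu a)^{1/2}$. Conditionally on $\{\partial_xu(0)<-a\}$, the function $y\mapsto\lambda^{-1}\big(u(2\nu y/\lambda)-u(0)\big)$ converges in probability to $-\tanh y$ as $a\to\infty$, locally uniformly with all derivatives.
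\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:explicit}
Let $d=1$ and $0<\ell<2\pi$. Then
\begin{equation}\label{eq:t6}
 \kappa\ge\frac4{9\pi Q(0)},\qquad\limsup_{a\to\infty}a^{-3}\log\P\big(u(\ell)-u(0)>a\big)\le-\frac2{9A(\ell)} .
\end{equation}
If $Q''$ is nondecreasing on $[0,\pi]$, then both inequalities are equalities and the upper limit is a limit.
\end{theorem}

The condition on $Q''$ holds for the single mode $\Lambda=\{1\}$. More generally it holds when $\Lambda\subset\mathbb N$ and $\sum_{j\ge2}j^6q_j\le q_1$, because $|\sin jx|\le j\sin x$ on $[0,\pi]$. The left tail of the increment is obtained by replacing $\ell$ with $2\pi-\ell$. As $\ell\to0$ we have $2/(9A(\ell))\sim2/(3B\ell^3)$, which is the form found in \cite{GM,Polyakov}.

\begin{remark}\label{rem:uniform}\rm
Each limit above has the form $\log\P=-(c+o(1))\lambda^3$, where $\lambda^{-3}$ is the normalizing factor. The proofs allow $\nu$ to vary (see Lemma \ref{lem:criterion}): the limits hold whenever $\lambda\to\infty$, $\nu/\lambda\to0$ and $\log\nu=o(\lambda^3)$. If the value at a point is replaced by the extremum over the torus, the last condition is not needed, and the asymptotics are uniform in $\nu\in(0,1]$.

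Our results concern tail probabilities on the logarithmic scale in the periodic setting. We make no claim about densities, prefactors or the equation on the whole space.
\end{remark}

\section{Burgers equation and stationary solution}\label{sec:stationary}

We prove a one-sided bound on second derivatives in Section \ref{subsec:burgers} and use it to construct the stationary solution in Section \ref{subsec:stat}.

\subsection{Burgers equation}\label{subsec:burgers}

For $\eps>0$, the substitution $Z=\exp(-(h-\omega)/2\eps)$ turns \eqref{eq:HJ} into a linear parabolic equation whose coefficients are continuous in $t$ and smooth in $x$. Hence smooth initial data give a unique global solution, which depends continuously on $\omega$.

For every $\eps\ge0$ the comparison principle holds (see \cite{CIL} for viscosity solutions): if $h,\tilde h$ solve \eqref{eq:HJ}, then $\max_x(h-\tilde h)$ is nonincreasing and $\min_x(h-\tilde h)$ is nondecreasing. In particular, if $h(0,0)=\tilde h(0,0)$, then
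\begin{equation}\label{eq:comparison}
 \|h(t)-\tilde h(t)\|_\infty\le\osc h(s)+\osc\tilde h(s),\qquad s\le t\wedge0 .
\end{equation}

The next lemma is the Oleinik--Kruzhkov estimate, as used in \cite{Bor16,BK}, with an additional control term whose constant we keep sharp.

\begin{lemma}\label{lem:oleinik}
Let $\eps>0$ and let $h$ solve \eqref{eq:HJ} on $[s,t]$. Suppose that $z\in C([s,t];C^\infty(\T^d))$ satisfies $\sup_r\|z(r)\|_{C^4}\le\rho$ and $\partial_r(\omega-z)=f\in L^2(s,t;\cH)$. Then $m(r)=S(h(r)-z(r))$ is absolutely continuous and
\begin{equation}\label{eq:riccati}
 m'\le-m^2+C\rho\,(m+\rho+\eps)+\sqrt B\,\|f\|_\cH\qquad\text{a.e.},
\end{equation}
where $C$ depends only on $d$. Moreover, for any initial datum,
\begin{equation}\label{eq:oleinik}
 S(h(t))\le\frac2{t-s}+C\Big(\rho(\omega;s,t)+\sqrt{\eps\rho(\omega;s,t)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $m=\max_{x,|e|=1}g\ge0$, where $g=\partial_e^2(h-z)$ satisfies
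\begin{equation*}
 \partial_rg=-|\nabla\partial_eh|^2-\nabla h\cdot\nabla(g+\partial_e^2z)+\eps\Delta(g+\partial_e^2z)+\partial_e^2f .
\end{equation*}
At a maximizer, $\nabla g=0$, $\Delta g\le0$ and $|\nabla\partial_eh|^2\ge(m+\partial_e^2z)^2\ge m^2-Cm\rho$. Proposition \ref{prop:sc} i) gives $|\nabla h|\le C(m+\rho)$. Now \eqref{eq:riccati} follows from \eqref{eq:CS} and Lemma \ref{lem:envelope}.

Next take $z=\omega-\omega(t)$, $f=0$ and $\rho=\rho(\omega;s,t)$. Then $m'\le-\frac12m^2+\frac12b^2$ with $b=C(\rho+\sqrt{\eps\rho})$. The function $r\mapsto2/(r-s)+b$ is a supersolution that blows up at $s$. Since $m(t)=S(h(t))$, this proves \eqref{eq:oleinik}.
\end{proof}

\subsection{Stationary solution}\label{subsec:stat}

\begin{proof}[\bf Proof of Proposition \ref{prop:stationary}]
{\bf Step 1: the set $\W_*$.} If $J(\omega)<\infty$, then
\begin{equation}\label{eq:quiet}
 \rho(\omega;t-T,t)\le C\sqrt{TJ_t(\omega)}\to0\qquad(t\to-\infty),
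\end{equation}
so $\omega\in\W_*$. For fixed $T,\delta>0$, the events $\{\rho(W;-(n+1)T,-nT)<\delta\}$, $n\ge1$, are independent and have the same probability. This probability is positive, since the support of a centered Gaussian measure contains $0$. By the Borel--Cantelli lemma, $W\in\W_*$ almost surely.

{\bf Step 2: uniqueness.} Let $\omega\in\W_*$ and $\delta>0$. By \eqref{eq:oleinik} and Proposition \ref{prop:sc} i), there are times $s_\delta<t_\delta<-1/\delta$ such that every solution on $[s_\delta,\infty)$ has $\osc h(t_\delta)\le\delta$. By \eqref{eq:comparison}, any two such solutions vanishing at $(0,0)$ differ by at most $2\delta$ on $[t_\delta,\infty)$. This proves uniqueness.

{\bf Step 3: existence.} Let $h^s$ be the solution with zero datum at time $s$. By Step 2, $h^s-h^s(0,0)$ converges locally uniformly as $s\to-\infty$. Lemma \ref{lem:heat} i), applied to $Z$, shows that all $x$-derivatives converge too. The limit is a solution on $\R$. It is Borel in $\omega$ as a pointwise limit of continuous maps.
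\end{proof}

\section{Large deviation principle}\label{sec:LDP}

Section \ref{subsec:skeleton} establishes the convergence of stationary solutions to solutions of the skeleton equation. Section \ref{subsec:LDP} deduces Theorem \ref{thm:LDP}.

\subsection{Skeleton equation}\label{subsec:skeleton}

\begin{definition}
Let $J(\omega)<\infty$. An \emph{approximating sequence} for $\omega$ is a sequence $(\eps_n,\omega_n)\in(0,\infty)\times\W_*$ with $\eps_n\to0$ and $\omega_n\to\omega$ in $\W$. Given such a sequence, we always write $h_n=\cG^{\eps_n}(\omega_n)$.
\end{definition}

Convergence in $\W$ gives no uniform control of $\omega_n$ in the remote past. The next lemma shows that none is needed.

\begin{lemma}\label{lem:conv}
If $J(\omega)<\infty$, then \eqref{eq:skeleton} has a unique solution $h=\cG^0(\omega)$. For every approximating sequence the following hold.
\begin{enumerate}[i)]
\item $S(h_n(t))$ is bounded uniformly in $n$ and locally uniformly in $t$.
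\item $h_n\to h$ locally uniformly, and $\nabla h_n\to\nabla h$ in $\mathcal E$.
\item For every $t\in\R$,
\begin{equation}\label{eq:Sbound}
 S(h(t))^3\le\limsup_{n\to\infty}S(h_n(t))^3\le\tfrac32B\,J_t(\omega).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Uniqueness follows by letting $s\to-\infty$ in \eqref{eq:comparison}. Approximating sequences exist, since one may take $\omega_n=\omega$. Part i) follows from \eqref{eq:oleinik} with $s=t-1$.

The same estimate gives $\limsup_nS(h_n(t))\le2/T+C\rho(\omega;t-T,t)$ for every $T$. Hence, by \eqref{eq:quiet},
\begin{equation}\label{eq:forget}
 \lim_{t\to-\infty}\limsup_{n\to\infty}S(h_n(t))=0 .
\end{equation}

Put $w_n=h_n-\omega_n$. On a compact time interval, $\nabla h_n$ and $\nabla w_n$ are uniformly bounded by i). Let $\bar w_n$ be a mollification of $w_n$ in $x$ at scale $\eps_n$. Then $|w_n-\bar w_n|\le C\eps_n$, and \eqref{eq:HJ} gives $|\partial_t\bar w_n|\le C$. Therefore
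\begin{equation*}
 |w_n(t,x)-w_n(s,y)|\le C\big(|x-y|+|t-s|+\eps_n\big),\qquad w_n(0,0)=0 .
\end{equation*}
So every subsequence has a locally uniformly convergent subsequence, with a locally Lipschitz limit $w$. By the stability of viscosity solutions \cite{CIL}, $w+\omega$ solves \eqref{eq:HJ} with $\eps=0$. By \eqref{eq:forget}, it solves \eqref{eq:skeleton}. This proves existence, and uniqueness gives the convergence of the whole sequence.

If $t_n\to t$, then $h_n(t_n)\to h(t)$ uniformly. By Proposition \ref{prop:sc} iii), the gradients converge in $L^p$. This proves ii).

For iii), fix $s<t$ and apply \eqref{eq:riccati} with $z=\omega_n-\omega$ and $f=\dot\omega$. The corresponding functions $m_n$ are bounded on $[s,t]$, and $\rho\to0$. Thus
\begin{equation*}
 \tfrac13(m_n^3)'\le-m_n^4+\sqrt B\,m_n^2\|\dot\omega\|_\cH+o(1)\le\tfrac14B\|\dot\omega\|_\cH^2+o(1),
\end{equation*}
where $o(1)$ is uniform on $[s,t]$. Integrate, let $n\to\infty$, and then let $s\to-\infty$ using \eqref{eq:forget}. This gives the second inequality in \eqref{eq:Sbound}. The first is the lower semicontinuity of $S$.
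\end{proof}

\begin{remark}\label{rem:stop}\rm
By \eqref{eq:comparison}, replacing $\omega$ with $\omega(\cdot\wedge0)$ does not change $\cG^0(\omega)$ for $t\le0$. It does not increase $J$ either. So in \eqref{eq:kappa} we may assume that $\omega(t)=0$ for $t\ge0$. In that case $h=\cG^0(\omega)$ is given for $t>0$ by the Hopf--Lax formula \cite{CaSi}
\begin{equation}\label{eq:HL}
 h(t,x)=\min_{y\in\R^d}\Big\{h(0,y)+\frac{|x-y|^2}{2t}\Big\}.
\end{equation}
\end{remark}

\subsection{Large deviation principle for stationary solution}\label{subsec:LDP}

We use Schilder's theorem in a sequential form. A \emph{cluster point} of sets $E_n\subset\W$ is the limit of a sequence $\omega_i\in E_{n_i}$ with $n_i\to\infty$.

\begin{lemma}\label{lem:transfer}
Let $\lambda_n\to\infty$ and let $E_n\subset\W_*$ be Borel sets.
\begin{enumerate}[i)]
\item The set $F$ of cluster points of $(E_n)$ is closed, and
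$\limsup_n\lambda_n^{-3}\log\P(W_{\lambda_n}\in E_n)\le-\inf_FJ$.
\item If $\omega$ is not a cluster point of $(\W_*\setminus E_n)$, then
$\liminf_n\lambda_n^{-3}\log\P(W_{\lambda_n}\in E_n)\ge-J(\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_N$ be the closure of $\bigcup_{n\ge N}E_n$, so that $F=\bigcap_NF_N$. By Lemma \ref{lem:schilder}, the upper limit in i) is at most $-\inf_{F_N}J$. Since $J$ has compact level sets, $\inf_{F_N}J$ increases to $\inf_FJ$.

In ii), there is an open set $G\ni\omega$ with $G\cap\W_*\subset E_n$ for all large $n$. Since $W_{\lambda_n}\in\W_*$ almost surely, the lower bound in Lemma \ref{lem:schilder} applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:LDP}]
We first show that $\nabla\cG^0$ is continuous on $\{J<\infty\}$. Let $\omega_n\to\omega$ in this set. By Lemma \ref{lem:conv}, we can choose $\eps_n\to0$ so that the distance between $\nabla\cG^{\eps_n}(\omega_n)$ and $\nabla\cG^0(\omega_n)$ tends to zero. The same lemma gives $\nabla\cG^{\eps_n}(\omega_n)\to\nabla\cG^0(\omega)$, which proves the continuity. Hence $\{\cI\le M\}$ is the continuous image of the compact set $\{J\le M\}$, and $\cI$ is good.

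Let $\lambda_n\to\infty$ and $\eps_n=\nu(\lambda_n)/\lambda_n$. For a Borel set $\Gamma\subset\mathcal E$ put $E_n=\{\omega\in\W_*:\nabla\cG^{\eps_n}(\omega)\in\Gamma\}$. By \eqref{eq:scaling}, $\P(u^\nu_{\lambda_n}\in\Gamma)=\P(W_{\lambda_n}\in E_n)$.

If $\Gamma$ is closed, Lemma \ref{lem:conv} shows that every cluster point $\omega$ of $(E_n)$ with finite energy has $\nabla\cG^0(\omega)\in\Gamma$. If $\Gamma$ is open and $\nabla\cG^0(\omega)\in\Gamma$, it shows that $\omega$ is not a cluster point of $(\W_*\setminus E_n)$. Lemma \ref{lem:transfer} gives the upper and the lower bound. The last assertion is the contraction principle \cite[Theorem 4.2.1]{DZ}.
\end{proof}

\section{Tail asymptotics}\label{sec:tails}

Section \ref{subsec:layers} describes the shock layers. Section \ref{subsec:tails} reduces tail estimates to deterministic statements and proves Theorems \ref{thm:tails} and \ref{thm:derivatives}. Section \ref{subsec:explicit} proves Theorem \ref{thm:explicit}. Throughout, $h=\cG^0(\omega)$.

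\subsection{Shock layers}\label{subsec:layers}

For a compactly supported probability measure $\mu$ on $\R^d$, put
\begin{equation*}
 H_\mu(y)=-\log\int e^{-p\cdot y}\,\mu(\d p).
\end{equation*}
The derivatives of $H_\mu$ at $0$ are, up to sign, the cumulants of $\mu$. In particular, $-\Delta H_\mu(0)$ is the variance $\min_b\int|p-b|^2\mu(\d p)$.

The next lemma rests on Widder's representation theorem, which also classifies the bounded entire solutions of the unforced Burgers equation; see \cite{GS}.

\begin{lemma}\label{lem:layer}
Take an approximating sequence for $\omega$, and let $(t_n,x_n)\to(t,x)$. Then there is a probability measure $\mu$ supported in $\partial^+h(t)(x)$ such that, along a subsequence,
\begin{equation*}
 \frac{h_n(t_n,x_n+2\eps_ny)-h_n(t_n,x_n)}{2\eps_n}\to H_\mu(y)
\end{equation*}
locally uniformly in $y$ with all derivatives. Consequently, for every $k\ge0$ and $T>0$,
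\begin{equation}\label{eq:derivative-bound}
 \sup_n\sup_{|t|\le T}\eps_n^k\|\nabla^{k+1}h_n(t)\|_\infty<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_n=\omega_n-\omega_n(t_n)$ and
\begin{equation*}
 H_n(s,y)=\frac{(h_n-z_n)(t_n+2\eps_ns,\,x_n+2\eps_ny)-h_n(t_n,x_n)}{2\eps_n}.
\end{equation*}
Then
\begin{equation}\label{eq:Hn}
 \partial_sH_n+\tfrac12|\nabla H_n+\mathbf a_n|^2=\tfrac12\Delta H_n+\mathbf b_n,
\end{equation}
where $\mathbf a_n$ and $\mathbf b_n$ are $\nabla z_n$ and $\eps_n\Delta z_n$ evaluated at $(t_n+2\eps_ns,x_n+2\eps_ny)$. Since $\omega_n\to\omega$, both tend to zero locally uniformly with all $y$-derivatives.

By Lemma \ref{lem:conv} i), $\nabla H_n$ is bounded, uniformly in $n$ and $y$ and locally uniformly in $s$. Integrating \eqref{eq:Hn} against a bump function $\chi$ shows that $\frac{\d}{\d s}\int H_n\chi\,\d y$ is bounded. As $H_n(0,0)=0$, the functions $H_n$ are locally uniformly bounded. Now $Z_n=e^{-H_n}$ solves
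\begin{equation*}
 \partial_sZ_n=\tfrac12\Delta Z_n-\mathbf a_n\cdot\nabla Z_n+\big(\tfrac12|\mathbf a_n|^2-\mathbf b_n\big)Z_n .
\end{equation*}
By Lemma \ref{lem:heat} i), a subsequence converges with all $y$-derivatives to a positive solution of $\partial_sZ=\frac12\Delta Z$ on $\R\times\R^d$ with $Z(0,0)=1$. By Lemma \ref{lem:heat} ii), $Z(0,y)=\int e^{-p\cdot y}\mu(\d p)$ for a probability measure $\mu$.

For each $y$, Proposition \ref{prop:sc} iii) gives
\begin{equation*}
 \frac{\int p\,e^{-p\cdot y}\mu(\d p)}{\int e^{-p\cdot y}\mu(\d p)}=\lim_n\nabla h_n(t_n,x_n+2\eps_ny)\in\partial^+h(t)(x).
\end{equation*}
Take $y=-\sigma e$ with $|e|=1$, multiply by $e$, and let $\sigma\to\infty$. We find that the $\mu$-essential supremum of $e\cdot p$ is at most $\max\{e\cdot p:p\in\partial^+h(t)(x)\}$. Since $\partial^+h(t)(x)$ is closed and convex, it contains the support of $\mu$.

Finally, if \eqref{eq:derivative-bound} failed, the first assertion applied at a convergent subsequence of maximizing points would give a contradiction.
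\end{proof}

The measure $\mu$ depends on the approximating sequence, and at a given time the layers need not have the steepest possible profile. We therefore average in time. The role of the smallest ball containing the superdifferential in the inviscid limit was found by Bogaevsky \cite{Bogaevsky}; see also \cite{KS}.

\begin{lemma}\label{lem:shock}
Suppose that $J(\omega)<\infty$, $\omega(t)=0$ for $t\ge0$, and $r=R(h(0))>0$. Take an approximating sequence and put $N_n(t)=\max_x\big(-2\eps_n\Delta h_n(t,x)\big)$. Then, for all $\eta,\tau>0$,
\begin{equation*}
 \liminf_{n\to\infty}\Leb\{t\in[0,\tau]:N_n(t)>r^2-\eta\}>0 .
\end{equation*}
\end{lemma}

\begin{proof}
It suffices to treat small $\tau$. Let $K=S(h(0))>0$. Choose $x_0$ with $\rad\partial^+h(0)(x_0)=r$, and let $b$ be the center of the smallest enclosing ball. Since the ball is minimal, $b$ lies in the convex hull of the contact points. So for every $y\in\R^d$ there is a vector $p$ with
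\begin{equation*}
 b+p\in\partial^+h(0)(x_0),\qquad|p|=r,\qquad p\cdot y\le0 .
\end{equation*}
Define
\begin{equation*}
 \psi(t,y)=h(t,x_0+bt+y)-h(0,x_0)-b\cdot y-\tfrac12|b|^2t .
\end{equation*}
Using the competitor $x_0+y-tp$ in \eqref{eq:HL}, and then Proposition \ref{prop:sc} ii), we get for $t\ge0$
\begin{equation}\label{eq:psi}
 \psi(t,y)\le p\cdot y-\tfrac12r^2t+\tfrac12K|y-tp|^2\le-\tfrac12r^2t+K|y|^2+Kr^2t^2 .
\end{equation}
Also $\psi(t,0)\ge-Ct$ on $[0,1]$, because $h$ is Lipschitz there.

Define $\psi_n$ in the same way, with $w_n=h_n-\omega_n$ in place of $h$ in the first term. Then $\psi_n\to\psi$ uniformly on $[0,1]\times\R^d$. Let
\begin{equation*}
 M_n(t)=\max_{|y|\le1}\big\{\psi_n(t,y)-2K|y|^2\big\}.
\end{equation*}
By \eqref{eq:psi}, $M_n(0)\to0$ and $M_n(\tau)\le-\frac12r^2\tau+Kr^2\tau^2+o(1)$. Comparing with $y=0$, we see that for $t\le\tau$ every maximizer satisfies $|y|^2\le C\tau+o(1)$. For small $\tau$ and large $n$ it is therefore interior, so $\nabla w_n=b+4Ky$ at the point $(t,x_0+bt+y)$.

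Since $\nabla\omega_n\to0$ uniformly on $[0,\tau]$, Lemma \ref{lem:envelope} gives, for almost every $t\in[0,\tau]$,
\begin{equation*}
 M_n'=\eps_n\Delta h_n-\tfrac12|\nabla h_n|^2+b\cdot\nabla w_n-\tfrac12|b|^2
 =\eps_n\Delta h_n-8K^2|y|^2+o(1)\ge-\tfrac12N_n-C\tau-o(1).
\end{equation*}
Here $C$ does not depend on $\tau$, and $o(1)$ is uniform in $t$. Integration yields
\begin{equation*}
 \liminf_{n\to\infty}\frac1\tau\int_0^\tau N_n(t)\,\d t\ge r^2-C\tau .
\end{equation*}
By \eqref{eq:derivative-bound}, the functions $N_n$ are uniformly bounded on $[0,\tau]$. The claim follows once $C\tau<\eta$.
\end{proof}

\subsection{Tails of the velocity and its derivatives}\label{subsec:tails}

For $\eps>0$ and $\varphi\in C^\infty(\T^d)$, we consider the following functions $O_\eps\varphi$ on $\T^d$, each with a degree $\alpha$:
\begin{equation*}
\begin{array}{lll}
 \text{(a)} & |\nabla\varphi|, & \alpha=1;\\
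 \text{(b)} & \max_{|e|=1}\partial_e^2\varphi, & \alpha=1;\\
 \text{(c)} & -2\eps\Delta\varphi, & \alpha=2;\\
 \text{(d)} & (2\eps)^k|\nabla^{k+1}\varphi|, & \alpha=k+1;\\
 \text{(e)} & \pm(2\eps)^k\partial_x^{k+1}\varphi/m_k^\pm\quad(d=1), & \alpha=k+1;\\
 \text{(f)} & \varphi'(\cdot+\ell)-\varphi'\quad(d=1), & \alpha=1 .
\end{array}
\end{equation*}
In each case $O_{\nu/\lambda}(\varphi/\lambda)=\lambda^{-\alpha}O_\nu\varphi$. The probabilities in \eqref{eq:t1}--\eqref{eq:t6} all have the form
\begin{equation*}
 P(\nu,\lambda)=\P\big(O_\nu[\cG^\nu(W)(0)](0)>\lambda^\alpha\big).
\end{equation*}
Let $P^*(\nu,\lambda)\ge P(\nu,\lambda)$ be the same probability with the maximum over $\T^d$ in place of the value at $x=0$.

Given $O$, we say that a path $\omega$ of finite energy \emph{reaches the level} $r>0$ if every approximating sequence satisfies
\begin{equation*}
 \liminf_{n\to\infty}\Leb\big\{t\in[0,1]:\max_xO_{\eps_n}h_n(t)>r^\alpha\big\}>0 .
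\end{equation*}

\begin{lemma}\label{lem:criterion}
Let $\lambda_n\to\infty$ and $\nu_n/\lambda_n\to0$.
\begin{enumerate}[i)]
\item Let $c>0$. Suppose that, for every $\omega$ of finite energy and every approximating sequence,
\begin{equation}\label{eq:U}
 \limsup_n\max_xO_{\eps_n}h_n(0)\le(J(\omega)/c)^{\alpha/3}.
\end{equation}
Then $\limsup_n\lambda_n^{-3}\log P^*(\nu_n,\lambda_n)\le-c$.
\item If $\omega$ reaches the level $r$, then $\liminf_n\lambda_n^{-3}\log P^*(\nu_n,\lambda_n)\ge-J(\omega)/r^3$. The same bound holds for $P$ if $\log\nu_n=o(\lambda_n^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Put $\eps_n=\nu_n/\lambda_n$ and $E_n=\{\omega\in\W_*:\max_xO_{\eps_n}[\cG^{\eps_n}(\omega)(0)]>1\}$. By \eqref{eq:scaling}, $P^*=\P(W_{\lambda_n}\in E_n)$. By \eqref{eq:U}, every cluster point of $(E_n)$ has $J\ge c$. Apply Lemma \ref{lem:transfer} i).

ii) Fix $0<r'<r$, and put $\lambda_n'=\lambda_n/r'$ and $\eps_n=\nu_n/\lambda_n'$. For $\tilde\omega\in\W_*$ let
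\begin{equation*}
 V_n(\tilde\omega)=\big\{(t,x)\in[0,1]\times\T^d:\ O_{\eps_n}[\cG^{\eps_n}(\tilde\omega)(t)](x)>(r')^\alpha\big\},
\end{equation*}
and let $V_n^*(\tilde\omega)$ be its projection on the time axis. Scaling, stationarity and Fubini's theorem give
\begin{equation*}
 P^*(\nu_n,\lambda_n)=\mathbb E\Leb V_n^*(W_{\lambda_n'}),\qquad P(\nu_n,\lambda_n)=(2\pi)^{-d}\,\mathbb E\Leb V_n(W_{\lambda_n'}).
\end{equation*}
Let $E_n$ be the set of $\tilde\omega\in\W_*$ with $\Leb V_n^*\ge1/\lambda_n$ and $\Leb V_n\ge\eps_n^{2d+1}$.

Along any approximating sequence for $\omega$, \eqref{eq:derivative-bound} shows that $O_{\eps_n}h_n(t)$ is $C\eps_n^{-2}$-Lipschitz in $x$ for $t\in[0,1]$. Thus, whenever its maximum exceeds $r^\alpha$, it exceeds $(r')^\alpha$ on a ball of radius $c'\eps_n^2$, with $c'>0$ independent of $n$ and $t$. Since $\omega$ reaches the level $r$, it follows that $\omega$ is not a cluster point of $(\W_*\setminus E_n)$.

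By Lemma \ref{lem:transfer} ii), $\liminf_n\lambda_n^{-3}\log\P(W_{\lambda_n'}\in E_n)\ge-J(\omega)/(r')^3$. The factor $1/\lambda_n$ is negligible on this scale, and so is $\eps_n^{2d+1}$ when $\log\nu_n=o(\lambda_n^3)$. Let $r'\uparrow r$.
\end{proof}

\begin{remark}\label{rem:lsc}\rm
In cases (a), (b) and (f) we have $\max_xO_\eps\varphi=\Psi(\varphi)$, where $\Psi$ is lower semicontinuous on $C(\T^d)$. Namely, $\Psi(\varphi)$ is, respectively, the Lipschitz constant of $\varphi$, the number $S(\varphi)$, or the supremum of the difference quotients of $\varphi(\cdot+\ell)-\varphi$. If $\Psi(h(0))>r$, then $\Psi>r$ in a neighborhood of $h(0)$. By Lemma \ref{lem:conv} ii), $\omega$ therefore reaches every level $r<\Psi(h(0))$.
\end{remark}

We next show that \eqref{eq:Sbound} is sharp. For $d=1$ the control below is the instanton of \cite{GM}; the point is to verify that no shock destroys it.

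\begin{lemma}\label{lem:ramp}
There is a path $\omega$ with $J(\omega)=2/(3B)$ and $S(h(0))\ge1$. Moreover, $0<\kappa_0\le\kappa<\infty$.
\end{lemma}

\begin{proof}
Let $e$ attain the maximum defining $B$, and put
\begin{equation*}
 G(x)=\sum_jq_j(j\cdot e)^2\big(1-\cos(j\cdot x)\big),\qquad\bar G=\sum_jq_j(j\cdot e)^2 .
\end{equation*}
Then $G$ is even and nonnegative, $G(0)=0$, and $\partial_e^2G(0)=\|G-\bar G\|_\cH^2=B$. By the Cauchy--Schwarz inequality, $\nabla^2G\le B\,\mathrm{Id}$. Hence $0\le G(x-\nabla G(x)/B)\le G(x)-|\nabla G(x)|^2/(2B)$, that is, $|\nabla G|^2\le2BG$.

For $t\le0$ let $\theta(t)=1/(B(1-t))$, so that $\theta'=B\theta^2$. Take $\dot\omega=2\theta'(G-\bar G)$ for $t<0$, and $\omega=0$ for $t\ge0$. Then $J(\omega)=2B\int_{-\infty}^0(\theta')^2\,\d t=2/(3B)$.

For $t<0$, the function $\tilde h=h+2\bar G\theta$ is a viscosity solution of
\begin{equation*}
 \partial_t\tilde h+\tfrac12|\nabla\tilde h|^2=2\theta'G .
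\end{equation*}
The function $\theta G$ is a subsolution, because $\frac12\theta^2|\nabla G|^2\le\theta'G$. So $\min_x(\tilde h-\theta G)$ is nondecreasing. Moreover, $\partial_t\tilde h\le2\theta'G$ almost everywhere and $G(0)=0$, so by continuity $\tilde h(t,0)$ is nonincreasing. For $s<0$ we obtain
\begin{equation*}
 \tilde h(0,x)-G(x)/B\ge\min\tilde h(s)-\theta(s)\max G\ge\tilde h(0,0)-\osc h(s)-\theta(s)\max G .
\end{equation*}
Letting $s\to-\infty$ gives $h(0,x)-h(0,0)\ge G(x)/B$. Second differences at $0$ in the direction $e$ now show that $S(h(0))\ge1$.

Since $R(\varphi)\le\|\nabla\varphi\|_\infty\le CS(\varphi)$, estimate \eqref{eq:Sbound} gives $\kappa\ge\kappa_0>0$. To show that $\kappa<\infty$, keep the same $\omega$ and suppose that $R(h(t))=0$ for some $t>0$. Then $h(t)$ is $C^1$, and the minimizer in \eqref{eq:HL} is $y=x-t\nabla h(t,x)$. By Brouwer's theorem, this map is onto $\R^d$. Thus $h(0,y)+|y|^2/(2t)$ has a supporting hyperplane at every point and is convex.

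This cannot hold for all $t>0$, because $h(0)$ is periodic and not constant. So $R(h(t))>0$ for some $t$. Shifting $\omega$ in time gives $\kappa<\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:tails}]
We apply Lemma \ref{lem:criterion} in cases (a)--(d).

{\bf Case (a).} Proposition \ref{prop:sc} iii) gives $\limsup_n\|\nabla h_n(0)\|_\infty\le\|\nabla h(0)\|_\infty$. Hence \eqref{eq:U} holds with $c=\kappa_0$. Remark \ref{rem:lsc} and the definition of $\kappa_0$ give the matching lower bound. This proves \eqref{eq:t1}.

{\bf Case (b).} By \eqref{eq:Sbound}, condition \eqref{eq:U} holds with $c=2/(3B)$. Remark \ref{rem:lsc} and Lemma \ref{lem:ramp} give the lower bound. This proves \eqref{eq:t2}.

{\bf Case (c).} Apply Lemma \ref{lem:layer} with $t_n=0$ at maximizing points $x_n$, along a subsequence realizing the upper limit in \eqref{eq:U}. This limit is the variance of a measure supported in a ball of radius $R(h(0))$. So it is at most $R(h(0))^2\le(J(\omega)/\kappa)^{2/3}$.

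Conversely, by Lemma \ref{lem:shock}, a path of finite energy that vanishes for $t\ge0$ reaches every level below $R(h(0))$. With Remark \ref{rem:stop}, this proves \eqref{eq:t3}.

{\bf Case (d).} Cumulants of order $k+1\ge2$ are translation invariant and homogeneous. Hence $|\nabla^{k+1}H_\mu(0)|\le C_{k,d}\,r^{k+1}$ if $\mu$ is supported in a ball of radius $r$. As in case (c), \eqref{eq:U} holds with some $c>0$.

For the lower bound, fix $\omega$ as in Lemma \ref{lem:shock}. For $t\in[0,1]$ and large $n$, estimate \eqref{eq:oleinik} bounds $\|\nabla h_n(t)\|_\infty$ by a constant depending only on $\omega$. The Landau--Kolmogorov inequality gives
\begin{equation*}
 N_n(t)\le C\,\|\nabla h_n(t)\|_\infty^{1-1/k}\big(\eps_n^k\|\nabla^{k+1}h_n(t)\|_\infty\big)^{1/k}.
\end{equation*}
By Lemma \ref{lem:shock}, $\omega$ reaches a positive level. This proves \eqref{eq:t4}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:derivatives}]
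For part i) we use Lemma \ref{lem:criterion} in case (e).

{\bf Step 1: the upper bound.} If $\mu$ is supported in $[b-r,b+r]$, then $H_\mu'(y)=b-r\,g(ry)$ with $g$ as in Lemma \ref{lem:cumulant}. That lemma gives
\begin{equation*}
 \pm H_\mu^{(k+1)}\le m_k^\pm\,r^{k+1}.
\end{equation*}
By Lemma \ref{lem:layer}, the left side of \eqref{eq:U} is at most $R(h(0))^{k+1}$. So \eqref{eq:U} holds with $c=\kappa$.

{\bf Step 2: the lower bound.} Let $\omega$ and $r$ be as in Lemma \ref{lem:shock}, and let $0<r'<r$. We claim that there is $\eta>0$ with the following property: if $\mu$ is supported in an interval of length $2(r+\eta)$ and has variance at least $r^2-\eta$, then
\begin{equation}\label{eq:near}
 \sup_y\big(\pm H_\mu^{(k+1)}(y)\big)>m_k^\pm(r')^{k+1}.
\end{equation}
Suppose not. Translating $\mu$ does not change $H_\mu''$, so we may center the intervals at $0$. As $\eta\to0$, the counterexamples converge weakly to $\frac12(\delta_{-r}+\delta_r)$, the only measure on $[-r,r]$ with variance at least $r^2$. For this measure $H_\mu'(y)=-r\tanh(ry)$, and the supremum equals $m_k^\pm r^{k+1}$. Since the derivatives of $H_\mu$ converge pointwise, this is a contradiction.

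By Proposition \ref{prop:sc} iii), there is $\tau\in(0,1]$ with $R(h(t))\le r+\eta$ on $[0,\tau]$. Take an approximating sequence. For all large $n$ and all $t\in[0,\tau]$,
\begin{equation*}
 N_n(t)>r^2-\eta\quad\Longrightarrow\quad\max_xO_{\eps_n}h_n(t)>(r')^{k+1}.
\end{equation*}
Indeed, suppose that this fails at times $t_n$ along a subsequence. Apply Lemma \ref{lem:layer} at points where $N_n(t_n)$ is attained. The resulting measure satisfies the hypotheses of the claim and violates \eqref{eq:near}.

By Lemma \ref{lem:shock}, $\omega$ reaches the level $r'$. Letting $r'\uparrow r$ and optimizing over $\omega$ proves i).

{\bf Step 3: the conditioned profile.} Fix a neighborhood $\mathcal U$ of $-\tanh$ in $C^\infty(\R)$. Let $\lambda_n\to\infty$ and $\eps_n=\nu/\lambda_n$. Let $E_n$ be the set of $\omega\in\W_*$ for which $v=\partial_x\cG^{\eps_n}(\omega)(0)$ satisfies
\begin{equation*}
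 -2\eps_nv'(0)>1,\qquad v(2\eps_n\,\cdot)-v(0)\notin\mathcal U .
\end{equation*}
Suppose that a cluster point $\omega$ of $(E_n)$ has $J(\omega)\le\kappa$. Then $R(h(0))\le1$. Lemma \ref{lem:layer} at $(0,0)$ gives a measure $\mu$ with variance at least $1$, supported in an interval of length $2$. It must put mass $\frac12$ at each endpoint. Hence $H_\mu'-H_\mu'(0)=-\tanh$, which contradicts the definition of $E_n$.

So $J>\kappa$ on the closed set $F$ of cluster points. As $J$ has compact level sets, $\inf_FJ>\kappa$. By Lemma \ref{lem:transfer} i) and \eqref{eq:t3}, the conditional probability that the profile lies outside $\mathcal U$ tends to zero.
\end{proof}

\subsection{Explicit constants in dimension one}\label{subsec:explicit}

In this subsection $d=1$, $u_n=\partial_xh_n$ and $U=\partial_xh$. We first prove a two-point version of \eqref{eq:Sbound}. The proof propagates a one-sided modulus of continuity, in the manner of \cite{KNV}; here the modulus grows with the energy spent.

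\begin{lemma}\label{lem:twopoint}
For every $\omega$ of finite energy, every approximating sequence and every $\ell\in[0,2\pi]$,
\begin{equation*}
 \limsup_{n\to\infty}\max_x\big\{u_n(0,x+\ell)-u_n(0,x)\big\}\le\big(\tfrac92J(\omega)A(\ell)\big)^{1/3}.
\end{equation*}
\end{lemma}

\begin{proof}
For $\delta>0$ put $\Theta(t,\ell)=\big(\frac92(J_t(\omega)+\delta)(A(\ell)+\delta)\big)^{1/3}$. The inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:barrier}
 \partial_t\Theta+\Theta\,\partial_\ell\Theta=\frac{\Theta\,\|\dot\omega\|_\cH^2}{6(J_t+\delta)}+\frac{\Theta^2D}{3(A+\delta)}\ge\sqrt D\,\|\dot\omega\|_\cH .
\end{equation}
Let $\zeta_n=\partial_x(\omega_n-\omega)$ and $v_n=u_n-\zeta_n$. Then
\begin{equation*}
 \partial_tv_n+v_n\partial_xv_n=\eps_n\partial_x^2v_n+\partial_x\dot\omega+\mathcal R_n,\qquad
 \mathcal R_n=-\zeta_n\partial_xv_n-u_n\partial_x\zeta_n+\eps_n\partial_x^2\zeta_n .
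\end{equation*}
Define
\begin{equation*}
 M_n(t)=\max_{x\in\T,\ 0\le\ell\le2\pi}\big\{v_n(t,x+\ell)-v_n(t,x)-\Theta(t,\ell)\big\}.
\end{equation*}
Since $\Theta\ge\delta^{2/3}$, by \eqref{eq:forget} there is $T>0$ with $M_n(-T)<0$ for all large $n$.

Suppose that $M_n(t)>0$ for some $t\in[-T,0]$. A maximizer then has $0<\ell<2\pi$, and
\begin{equation*}
 \partial_xv_n(x+\ell)=\partial_xv_n(x)=\partial_\ell\Theta\ge0,\qquad\partial_x^2v_n(x+\ell)\le\partial_x^2v_n(x).
\end{equation*}
Both $\partial_\ell\Theta$ and $u_n$ are bounded, so $\mathcal R_n=o(1)$ at these two points, uniformly in $t$. By Lemma \ref{lem:envelope}, \eqref{eq:CS} and \eqref{eq:barrier}, almost everywhere on $\{M_n>0\}$,
\begin{equation*}
 M_n'\le-(\Theta+M_n)\partial_\ell\Theta+\sqrt D\,\|\dot\omega\|_\cH-\partial_t\Theta+o(1)\le o(1).
\end{equation*}
Hence $\limsup_nM_n(0)\le0$. Let $\delta\to0$.
\end{proof}

The next lemma constructs a control for which this bound is attained. It pulls two fluid particles apart, and the condition on $Q''$ keeps shocks out of their way.

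\begin{lemma}\label{lem:instanton}
Suppose that $Q''$ is nondecreasing on $[0,\pi]$, and let $0<\ell\le2\pi$. There is a path $\omega$ with $J(\omega)=\frac29A(\ell)$ such that $h(0)$ is even, $h(0)$ is $C^1$ on $(0,\pi)$, and
\begin{equation*}
 \tfrac12A(\ell)^{2/3}\in\partial^+h(0)(\ell/2).
\end{equation*}
\end{lemma}

\begin{proof}
{\bf Step 1: the control.} Let $\gamma$ solve $2\gamma'=A(2\gamma)^{2/3}$ for $t\le0$, with $\gamma(0)=\ell/2$. Since $A(s)\asymp s^3$ on $[0,2\pi]$, we have $\gamma'\asymp\gamma^2$. So $\gamma$ is positive and increasing on $(-\infty,0]$, it tends to $0$ at $-\infty$, and $\int_{-\infty}^0\gamma^2\,\d t<\infty$.

Put $\omega=0$ for $t\ge0$, and for $t<0$ put
\begin{equation*}
 \dot\omega(t,x)=-\tfrac43A(2\gamma)^{1/3}\sum_jq_j\,j\sin(j\gamma)\cos(jx).
\end{equation*}
The corresponding force is
\begin{equation*}
 f(t,x)=\partial_x\dot\omega(t,x)=\tfrac23A(2\gamma)^{1/3}\big(Q(x-\gamma)-Q(x+\gamma)\big).
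\end{equation*}
Since $D(2\gamma)=4\sum_jq_jj^2\sin^2(j\gamma)$, we have $\|\dot\omega\|_\cH^2=\frac49A(2\gamma)^{2/3}D(2\gamma)=\frac49\frac{\d}{\d t}A(2\gamma)$. Together with the equation for $\gamma$, this gives
\begin{equation}\label{eq:gamma}
 J_t(\omega)=\tfrac29A(2\gamma(t)),\qquad\gamma''=\tfrac13A(2\gamma)^{1/3}D(2\gamma)=f(t,\gamma).
\end{equation}

{\bf Step 2: there are no shocks in $(0,\pi)$.} For $x,\gamma\in[0,\pi]$, the point $x-\gamma$ is at least as close to $2\pi\Z$ as $x+\gamma$ is. Since $Q''$ is even, periodic and nondecreasing on $[0,\pi]$, it follows that $\partial_x^2f\le0$ on $[0,\pi]$.

Let $v$ solve the Burgers equation with viscosity $\eps>0$, force $f$ and zero datum at a time $s<0$. As $f$ is odd, $v$ is odd. So $v$ and $\xi=\partial_x^2v$ vanish at $0$ and $\pi$. Moreover,
\begin{equation*}
 \partial_t\xi+v\,\partial_x\xi+3(\partial_xv)\xi=\eps\partial_x^2\xi+\partial_x^2f .
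\end{equation*}
The maximum principle gives $\xi\le0$ on $[0,\pi]$. Let $s\to-\infty$ as in Section \ref{subsec:stat}, and then let $\eps\to0$ using Lemma \ref{lem:conv}. We find that $h(t)$ is even, and that $U(t,\cdot)$ is concave and nonnegative on $(0,\pi)$.

In particular, $U$ is locally Lipschitz in $x$ on $(-\infty,0]\times(0,\pi)$. By the equation $\partial_tU+U\partial_xU=f$, it is locally Lipschitz in $t$ there as well.

{\bf Step 3: $\gamma$ is a characteristic.} In this region the flow of $X'=U(t,X)$ is locally bi-Lipschitz. So $\frac{\d}{\d t}U(t,X)=f(t,X)$ along almost every trajectory, and by continuity along every trajectory.

Let $g(t)=U(t,\gamma(t))-\gamma'(t)$, a locally Lipschitz function of $t<0$. Fix $t$, and let $X$ be the trajectory with $X(t)=\gamma(t)$. By \eqref{eq:gamma}, as $s\downarrow0$,
\begin{align*}
 g(t+s)-g(t)&=U(t+s,\gamma(t+s))-U(t+s,X(t+s))+o(s),\\
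 X(t+s)-\gamma(t+s)&=g(t)s+o(s).
\end{align*}
By concavity and nonnegativity, the slope of $U(t+s,\cdot)$ between points $x_1<x_2$ of $(0,\pi)$ is at least $-U(t+s,x_2)/(\pi-x_2)$. Therefore
\begin{equation*}
 |g|'\le\frac{U(t,\gamma)}{\pi-\gamma}\,|g|\qquad\text{a.e.}
\end{equation*}
Since $U$ is odd, \eqref{eq:Sbound} and \eqref{eq:gamma} give $0\le U(t,\gamma)\le\gamma\,S(h(t))\le C\gamma^2$. Thus the coefficient above is integrable near $-\infty$, and $g(t)\to0$ as $t\to-\infty$. Gr\"onwall's inequality yields $g\equiv0$.

So $\gamma'(t)\in\partial^+h(t)(\gamma(t))$ for $t<0$. Let $t\uparrow0$ and use Proposition \ref{prop:sc} iii).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:explicit}]
By Lemma \ref{lem:twopoint}, condition \eqref{eq:U} holds in case (f) with $c=2/(9A(\ell))$. This gives the second inequality in \eqref{eq:t6}.

Let $J(\omega)<\infty$, and let $x<x'<x+2\pi$ be points where $h(0)$ is differentiable. Lemma \ref{lem:twopoint} and Proposition \ref{prop:sc} iii) give
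\begin{equation*}
 U(0,x')-U(0,x)\le\big(\tfrac92J(\omega)A(2\pi)\big)^{1/3}.
\end{equation*}
Let $x\downarrow x_0$ and $x'\uparrow x_0+2\pi$, where $x_0$ is the position of a largest jump. The left side tends to $U(0,x_0-)-U(0,x_0+)=2R(h(0))$. Hence $8R(h(0))^3\le18\pi Q(0)J(\omega)$, which is the first inequality in \eqref{eq:t6}.

Now let $Q''$ be nondecreasing on $[0,\pi]$, and take $\omega$ from Lemma \ref{lem:instanton}. If $\ell<2\pi$, then $U(0,\ell/2)-U(0,-\ell/2)=A(\ell)^{2/3}$. By Remark \ref{rem:lsc} and Lemma \ref{lem:criterion} ii), the lower limit of $a^{-3}\log\P(u(\ell)-u(0)>a)$ is at least $-J(\omega)/A(\ell)^2=-2/(9A(\ell))$.

If $\ell=2\pi$, then by symmetry $\partial^+h(0)(\pi)$ contains both of $\pm\frac12A(2\pi)^{2/3}$. Hence
\begin{equation*}
 \kappa\le\frac{8J(\omega)}{A(2\pi)^2}=\frac{16}{9A(2\pi)}=\frac4{9\pi Q(0)} .\qedhere
\end{equation*}
\end{proof}

\appendix

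\section{Analysis tools}\label{sec:tools}

The following properties of semiconcave functions are standard; see \cite[Chapters 2 and 3]{CaSi}. The inequalities in i) hold because, along each coordinate circle, the partial derivative has mean zero and its own derivative is at most $S(\varphi)$.

\begin{proposition}\label{prop:sc}
Let $\varphi\in C(\T^d)$ with $S(\varphi)<\infty$.
\begin{enumerate}[i)]
\item $\|\nabla\varphi\|_\infty+\osc\varphi\le C_dS(\varphi)$. The functional $S$ is lower semicontinuous on $C(\T^d)$.
\item $\partial^+\varphi(x)$ is the set of $p$ such that $\varphi(x+y)\le\varphi(x)+p\cdot y+\frac12S(\varphi)|y|^2$ for all $y\in\R^d$. It is nonempty, compact and convex, and its elements satisfy $|p|\le\|\nabla\varphi\|_\infty$. It is a singleton exactly when $\varphi$ is differentiable at $x$. If this holds at every point, then $\varphi$ is $C^1$.
\item Let $\varphi_n\to\varphi$ uniformly with $\sup_nS(\varphi_n)<\infty$. If $x_n\to x$ and $p_n\in\partial^+\varphi_n(x_n)$, then every limit point of $(p_n)$ lies in $\partial^+\varphi(x)$. Consequently, $\nabla\varphi_n\to\nabla\varphi$ boundedly almost everywhere, and
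\begin{equation*}
 \limsup_n\|\nabla\varphi_n\|_\infty\le\|\nabla\varphi\|_\infty,\qquad\limsup_nR(\varphi_n)\le R(\varphi).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:envelope}
Let $X$ be a compact metric space and $g\in W^{1,1}(s,t;C(X))$. Then $M(r)=\max_Xg(r)$ is absolutely continuous. For almost every $r$, we have $M'(r)=\partial_rg(r,\xi)$ at every maximizer $\xi$ of $g(r)$.
\end{lemma}

\begin{proof}
We have $|M(r)-M(r')|\le\|g(r)-g(r')\|_\infty$, which gives absolute continuity. For almost every $r$, both $M$ and the $C(X)$-valued map $g$ are differentiable at $r$. For a maximizer $\xi$ of $g(r)$, the function $M-g(\cdot,\xi)$ has a minimum at $r$, so its derivative vanishes there.
\end{proof}

The law of $W$ is a centered Radon Gaussian measure on $\W$ with Cameron--Martin norm $\sqrt{2J}$. Schilder's theorem for such measures \cite[Section 4.9]{Bogachev} reads as follows.

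\begin{lemma}\label{lem:schilder}
The functional $J$ has compact level sets in $\W$. As $\lambda\to\infty$, $\lambda^{-3/2}W$ satisfies the LDP in $\W$ with speed $\lambda^3$ and rate function $J$.
\end{lemma}

In the next lemma, i) follows from the interior $W^{1,2}_p$ estimates \cite{Krylov}, applied repeatedly after differentiating in $y$. Part ii) is due to Widder \cite{Widder} for $d=1$; see \cite{LZ} for all $d$.

\begin{lemma}\label{lem:heat}
\begin{enumerate}[i)]
\item Let $\sigma>0$ be fixed. Let $Z_n$ be solutions, smooth in $y$, of $\partial_sZ_n=\sigma\Delta Z_n+\mathbf a_n\cdot\nabla Z_n+\mathbf b_nZ_n$ on an open set. Suppose that $Z_n$, the coefficients and all $y$-derivatives of the coefficients are locally bounded, uniformly in $n$. Then a subsequence of $(Z_n)$ converges locally uniformly with all $y$-derivatives.
\item Every positive solution of $\partial_sZ=\frac12\Delta Z$ on $(-\infty,1)\times\R^d$ has the form $Z(s,y)=\int e^{-p\cdot y+|p|^2s/2}\mu(\d p)$ for a nonnegative Borel measure $\mu$ on $\R^d$.
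\end{enumerate}
\end{lemma}

The last lemma is the source of the constants $m_k^\pm$. It says that, among probability measures on an interval, each cumulant of order at least two takes its extreme values on measures supported by the endpoints.

\begin{lemma}\label{lem:cumulant}
Let $\mu$ be a probability measure on $[-1,1]$. Put $M(z)=\int e^{pz}\mu(\d p)$ and $g=M'/M$. Then, for all $k\ge1$ and $y\in\R$,
\begin{equation*}
 \inf_\R\tanh^{(k)}\le g^{(k)}(y)\le\sup_\R\tanh^{(k)} .
\end{equation*}
\end{lemma}

\begin{proof}
By dilating $\mu$ and passing to the limit, we may assume that $\mu$ is supported in $[-b,b]$ with $b<1$. For $|\operatorname{Im}z|\le\pi/2$ we have
\begin{equation*}
 \operatorname{Re}M(z)\ge\cos(b\pi/2)\,M(\operatorname{Re}z),\qquad|M'(z)|\le M(\operatorname{Re}z).
\end{equation*}
So $g$ is bounded on this closed strip and holomorphic in a neighborhood of it. Put $\varpi(s)=\pi^{-1}\operatorname{Im}g(s+i\pi/2)$. Symmetrizing $\operatorname{Im}(M'\overline M)$ gives
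\begin{equation*}
 \varpi(s)=\frac1{2\pi|M(s+i\pi/2)|^2}\iint(p-p')\sin\Big(\frac{\pi(p-p')}2\Big)e^{(p+p')s}\mu(\d p)\mu(\d p')\ge0,
\end{equation*}
because $|p-p'|\le2$.

Integrate $g(z)/\sinh^2(z-y)$ around the boundary of the strip. The only pole is at $z=y$, with residue $g'(y)$. Since $\sinh^2(s\pm i\pi/2)=-\cosh^2s$ and $g(\bar z)=\overline{g(z)}$, we obtain
\begin{equation*}
 g'(y)=\int_\R\tanh'(y-s)\,\varpi(s)\,\d s .
\end{equation*}
Integrating in $y$ gives $2\int\varpi=g(+\infty)-g(-\infty)\le2$. Thus $g^{(k)}=\tanh^{(k)}*\,\varpi$ with $\varpi\ge0$ and $\int\varpi\le1$. Since $\tanh^{(k)}$ vanishes at infinity, $\inf\tanh^{(k)}\le0\le\sup\tanh^{(k)}$, and the claim follows.
\end{proof}

\end{document}
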